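# Exponential mixing for nonlinear Schrödinger equations with noise localized in an arbitrary open set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish exponential mixing for weakly damped nonlinear Schrödinger equations on compact surfaces, with or without boundary, and on closed three-dimensional manifolds. The random force is bounded, may be finite dimensional, and may be supported in any open set. No geometric control condition is imposed. The damping may be arbitrarily small and the force arbitrarily large. The proof combines (i) a Carleman estimate with a weight that is nonlocal in time, following Filippas, Laurent and Léautaud, and (ii) Gevrey 2 regularity in time of all complete bounded trajectories.

## 1. Introduction and main results

### 1.1. Background and results

A randomly forced evolution equation is *exponentially mixing* if it has a unique stationary measure and the law of every solution converges to it exponentially fast. This paper concerns forces that act only in a small region $\omega$ of physical space. The equation must then carry the randomness out of $\omega$, and the question is which regions suffice.

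For parabolic equations there is an extensive theory of degenerate noise [HM06, KS12, KNS20]. In particular, Shirikyan [Shi15] proved exponential mixing for the two-dimensional Navier–Stokes system with bounded noise localized in an arbitrary open subset of space-time. His proof relies on parabolic smoothing and parabolic unique continuation.

For dispersive equations, the closest results known to us are the following.

- Debussche and Odasso [DO05] obtained polynomial mixing for the one-dimensional cubic Schrödinger equation, with noise on sufficiently many Fourier modes.
- Brzeźniak, Ferrario and Zanella [BFZ23] obtained unique ergodicity in dimension at most three when the damping is large.
- Liu, Wei, Xiang, Zhang and Zhao [LWXZZ24] proved exponential mixing for a cubic wave equation with localized noise and damping, under a geometric condition of multiplier type.
- Chen, Xiang, Zhang and Zhao [CXZZ25] proved exponential mixing for nonlinear Schrödinger equations on the circle, with localized noise and damping.

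In the last two works, every ray of geometric optics meets the support of the noise. We treat the Schrödinger equation in dimensions two and three with no condition on $\omega$. To our knowledge, even uniqueness of the stationary measure was open in this setting.

Let $\mathcal M$ be a smooth compact connected Riemannian manifold and $\Delta$ its Laplacian, with Dirichlet conditions if $\partial\mathcal M\neq\emptyset$. Set $\Lambda=1-\Delta$ and $H^s=D(\Lambda^{s/2})$, with $H^{-s}$ the dual space. We write $\|\cdot\|$ for $L^2$ norms. Functions are complex valued, but function spaces are regarded as real vector spaces. Given $\gamma>0$, consider
$$i\partial_tu+\Delta u+i\gamma u=f(|u|^2)u+\eta(t,x),\qquad u(0)=u_0\in\mathcal H,\tag{1.1}$$
in one of two cases:

- **(A)** $\dim\mathcal M=2$, $f$ is a real polynomial of degree $m\ge1$ with positive leading coefficient, and $\mathcal H=H^1$.
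- **(B)** $\dim\mathcal M=3$, $\partial\mathcal M=\emptyset$, $f(s)=s$ (so $m=1$), and $\mathcal H=H^2$.

The force has the structure used in [Shi15]. Let $E=H^1_0((0,1);H^2)$, whose elements we extend by zero to $t\in\mathbb R$. We take
$$\eta(t)=\sum_{k}\eta_k(t-k),\qquad \eta_k=\sum_{j\ge1}b_j\xi_{jk}e_j,\qquad b_j\in\mathbb R,\quad e_j\in E,$$
and call the $\eta_k$ the *blocks* of $\eta$. Fix a nonempty open interval $I\subset(0,1)$ and a nonempty open set $\omega\subset\operatorname{Int}\mathcal M$. We assume:

- **(N1)** The real random variables $\xi_{jk}$ are independent. The law of $\xi_{jk}$ has a Lipschitz density $\rho_j$ on $\mathbb R$, supported in $[-1,1]$, with $\rho_j(0)>0$.
- **(N2)** The closed real span of the $e_j$ in $L^2((0,1)\times\mathcal M)$ contains $L^2(I\times\omega)$.

**Definition 1.1.** For a Banach space $Y$, we write $c\in\mathcal G^2(\mathbb R;Y)$ if $c$ is smooth and $\sup_t\|\partial_t^kc(t)\|_Y\le CR^kk!^2$ for some $C,R$ and all $k$. For $e\in E$ and $R>0$ we set
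$$\|e\|_R=\sup_{k\ge0}\ \sup_{t\in\mathbb R}\frac{\|\partial_t^ke(t)\|_{H^2}}{R^kk!^2}\in[0,\infty].$$

For example, let $I=(t_1,t_2)$ and $\zeta(t)=\mathbf 1_I(t)\exp(-(t-t_1)^{-2}(t_2-t)^{-2})$. Let $\varphi_l\in C_c^\infty(\omega)$ span a dense subspace of $L^2(\omega)$. The functions $\zeta t^k\varphi_l$ and $i\zeta t^k\varphi_l$ vanish outside $I\times\omega$ and satisfy (N2). All their norms $\|\cdot\|_R$ are finite, because $\zeta$ has Gevrey order $3/2$.

**Theorem 1.2** (Exponential mixing from any open set). *Assume (A) or (B), together with (N1) and (N2). For all $B,R>0$ there are $N\in\mathbb N$ and $\delta>0$ with the following property. Suppose that $b_j=b_j'+b_j''$, where*
$$\sum_j|b_j'|\,\|e_j\|_R\le B,\qquad \sum_j|b_j''|\,\|e_j\|_E\le\delta,\qquad b_j\ne0\ \text{ for }j\le N.\tag{1.2}$$
*Then the Markov chain $(u(n))_{n\in\mathbb N}$ has a unique stationary measure $\nu$ on $\mathcal H$, and $\nu$ is carried by a bounded subset of $H^2$. Moreover, there is $c>0$, and for each $r$ a constant $C_r$, such that*
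$$\Big|\mathbb E\,\varphi(u(n))-\int\varphi\,d\nu\Big|\le C_r\,e^{-cn}\operatorname{Lip}(\varphi)\tag{1.3}$$
*for all $n$, all $\|u_0\|_{\mathcal H}\le r$ and all Lipschitz functions $\varphi:H^1\to\mathbb R$.*

The main case is $b''=0$. One may also take $b_j=0$ for $j>N$, so that finitely many random variables per unit time suffice.

### 1.2. Application to generic forces and to the stationary measure

Since Theorem 1.2 tolerates a remainder $b''$, it also applies to generic forces of finite smoothness.

**Corollary 1.3.** *Assume in addition that $\|e_j\|_E=1$ and $\|e_j\|_R<\infty$ for every $j$. Then the conclusions of Theorem 1.2 hold for all $(b_j)$ in an open dense subset of $\ell^1$.*

Indeed, a finitely supported sequence $b'$ satisfies the first inequality in (1.2) for some $B$. The corresponding open set $\{\|b-b'\|_{\ell^1}<\delta,\ b_1\cdots b_N\ne0\}$ has $b'$ in its closure.

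The next result shows that the randomness reaches every mode and every part of $\mathcal M$.

**Theorem 1.4** (Existence of densities). *In Theorem 1.2, suppose that $b''=0$ and that all $b_j$ are nonzero. Then the image of $\nu$ under any continuous real-linear surjection $\pi:L^2(\mathcal M)\to\mathbb R^l$ is absolutely continuous.*

### 1.3. Remarks

#### 1.3.1. Remarks on Gevrey regularity

The proof needs unique continuation from $I\times\omega$ for the equation linearized along a random trajectory. For merely smooth potentials, local unique continuation fails in dimension at least two [LZ82]. It holds for potentials that are analytic in time [Tat95, Hör97, RZ98]. But a trajectory that is analytic in time has an analytic force, and such a force is determined by its past.

Filippas, Laurent and Léautaud [FLL24] showed that Gevrey 2 regularity in time suffices. This class contains compactly supported functions, so it is compatible with independent blocks. That observation is the starting point of this paper.

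#### 1.3.2. Remarks on the damping and the noise

The damping in (1.1) acts on all of $\mathcal M$, whereas [LWXZZ24, CXZZ25] localize it as well. We do not treat noise that is white in time. The constants $N,\delta,c$ come from compactness arguments and are not explicit.

### 1.4. Idea of the proof, structure of the paper

As in [Shi15], we bring two nearby solutions closer by modifying the force of one of them in finitely many directions. Since the equation does not smooth, we do this near a compact attracting set, as in [LWXZZ24, CXZZ25].

The first step, in Section 2, is unique continuation for the linearized equation. The idea is that of [FLL24]: a Fourier multiplier in the Carleman weight confines time frequencies to $|D_t|\le\tau^2$, up to errors $e^{-c\tau}$, and Gevrey 2 coefficients can be conjugated by this multiplier. Proposition 2.1 is essentially contained in [FLL24], where $L^2$ solutions and antilinear terms are discussed separately. We need both at once, so we give a proof. It replaces their Gaussian multiplier by $e^{-\mu|D_t|^{1/2}}$, which makes the conjugation elementary.

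The second step, in Section 3, produces Gevrey coefficients. The only term of the linearized equation that can increase the $L^2$ norm is the antilinear one, and it is non-resonant. The linearized flow therefore contracts high frequencies for every $\gamma>0$. Applied to time derivatives, this shows that complete bounded trajectories inherit the Gevrey regularity of the force. For earlier regularity results on attractors, see [Gou96, OT98, HR03]. The use of asymptotic analyticity for unique continuation is due to Joly and Laurent [JL13]; see also [LL26].

Section 4 combines the two steps and proves the theorems. Appendix A contains the a priori bounds for (1.1).

## 2. The Carleman estimate

Set $P=i\partial_t+\Delta$ and $D_t=-i\partial_t$. This section proves the following statement.

**Proposition 2.1** (Unique continuation). *Let $q,\tilde q\in\mathcal G^2(\mathbb R;L^\infty(\mathcal M))$. Suppose that $z\in C(I;L^2)$ solves $Pz=qz+\tilde q\bar z$ in $I\times\operatorname{Int}\mathcal M$ and vanishes in $I\times\omega$. Then $z=0$.*

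### 2.1. The Carleman weight

Let $x_0\in\operatorname{Int}\mathcal M$. Let $\Psi(x)$ be smooth and real, with $\Psi(x_0)=0$ and $|\nabla\Psi(x_0)|=1$. Put $C_0=1+|\operatorname{Hess}\Psi(x_0)|$ and $\phi=\Psi+4C_0\Psi^2$. On a small neighborhood $V$ of $x_0$, the function $\phi$ has the sign of $\Psi$, and
$$\operatorname{Hess}\phi\ge-C_0,\qquad\operatorname{Hess}\phi(\nabla\phi,\nabla\phi)\ge4C_0,\qquad|\nabla\phi|^2\le2.\tag{2.1}$$
For $\mu>0$, define
$$Q_\tau=e^{-\mu|D_t|^{1/2}}e^{\tau\phi}.$$

**Lemma 2.2** (Carleman estimate). *There is $\tau_0$ such that, for $\tau\ge\tau_0$,*
$$\|Q_\tau w\|\le\tau^{-3/2}\|Q_\tau Pw\|+e^{-\mu\tau}\|e^{\tau\phi}w\|$$
*for every $w\in L^2(\mathbb R\times V)$ that is compactly supported in $x$ and satisfies $Pw\in H^{-1}(\mathbb R;L^2(V))$.*

*Proof.* For real $\sigma$, write $e^{\tau\phi}(\Delta-\sigma)e^{-\tau\phi}=P_1+P_2$, where
$$P_1=\Delta+\tau^2|\nabla\phi|^2-\sigma,\qquad P_2=-2\tau\nabla\phi\cdot\nabla-\tau\Delta\phi.$$
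For $v\in C_c^\infty(V)$, the classical integration by parts gives
$$2\operatorname{Re}(P_1v,P_2v)=\int4\tau\operatorname{Hess}\phi(\nabla v,\nabla\bar v)+\big(4\tau^3\operatorname{Hess}\phi(\nabla\phi,\nabla\phi)-\tau\Delta^2\phi\big)|v|^2.$$
If $|\sigma|\le\tau^2$, then also $\|\nabla v\|^2\le\|P_1v\|\|v\|+3\tau^2\|v\|^2$. By (2.1), for large $\tau$,
$$\|(P_1+P_2)v\|^2\ge\|P_1v\|^2-4C_0\tau\|P_1v\|\|v\|+(4C_0\tau^3-C\tau)\|v\|^2\ge\tau^3\|v\|^2.$$
This extends to compactly supported $H^2$ functions.

Let $\hat w(\sigma)$ be the Fourier transform of $w$ in time. By ellipticity it belongs to $H^2$ for almost every $\sigma$. For $|\sigma|\le\tau^2$, apply the last inequality to $e^{\tau\phi}\hat w(\sigma)$. For $|\sigma|>\tau^2$, use $e^{-\mu|\sigma|^{1/2}}\le e^{-\mu\tau}$. Plancherel's theorem gives the result. ∎

### 2.2. Conjugation with a Gevrey function

**Lemma 2.3.** *Let $c\in\mathcal G^2(\mathbb R;L^\infty(\mathcal M))$ have compact support in time. For all sufficiently small $\mu>0$ there is $C$, independent of $\tau$ and $\phi$, such that*
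$$\|Q_\tau(cw)\|+\|Q_\tau(c\bar w)\|\le C\|Q_\tau w\|,\qquad w\in L^2(\mathbb R\times V).$$

*Proof.* Integration by parts gives $\|\hat c(\sigma)\|_{L^\infty}\le C(Rk^2/|\sigma|)^k$ for all $k$. Optimizing in $k$, we get $\|\hat c(\sigma)\|_{L^\infty}\le Ce^{-2\mu|\sigma|^{1/2}}$ for small $\mu$. Since
$$e^{-\mu|\sigma|^{1/2}}\le e^{\mu|\sigma-\sigma'|^{1/2}}e^{-\mu|\sigma'|^{1/2}},$$
Young's convolution inequality bounds the first term. The multiplier is real and even, so $Q_\tau\bar w=\overline{Q_\tau w}$. This bounds the second term. ∎

### 2.3. Using the Carleman estimate: proof of Proposition 2.1

Choose a compactly supported $\zeta\in\mathcal G^2(\mathbb R;\mathbb R)$ equal to $1$ on $I$. Fix $\mu$ so that Lemma 2.3 applies to $\zeta$, $t\zeta$, $\zeta q$ and $\zeta\tilde q$.

Let $\mathcal O\supset\omega$ be the largest open subset of $\operatorname{Int}\mathcal M$ such that $z=0$ in $I\times\mathcal O$. Suppose that $\mathcal O\ne\operatorname{Int}\mathcal M$. By connectedness, there is a closed coordinate ball that lies in $\mathcal O$ except for one boundary point $x_0\notin\mathcal O$. Let $\Psi$ be a defining function of this ball, positive inside and normalized as in Section 2.1.

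Shrink $V$ so that $\phi\le\mu/2$ on $V$, and take $\chi\in C_c^\infty(V)$ equal to $1$ near $x_0$. There is $c_0\in(0,\mu/2)$ such that $\phi\le-c_0$ on $\operatorname{supp}\nabla\chi\setminus\mathcal O$.

Now fix $t_0\in I$, and $\theta\in C_c^\infty(I;\mathbb R)$ equal to $1$ near $t_0$. Choose $M$ such that $M(t-t_0)^2\ge\mu$ on $\operatorname{supp}\theta'$. The constants $C$ below may depend on these choices, but $c_0$ does not. The function $v=e^{-M\tau(t-t_0)^2}\theta z$ satisfies
$$Pv=\zeta\big(q-2iM\tau(t-t_0)\big)v+\zeta\tilde q\,\bar v+ie^{-M\tau(t-t_0)^2}\theta'z.$$
Lemma 2.3 therefore gives
$$\|Q_\tau\chi Pv\|\le C\tau\|Q_\tau\chi v\|+Ce^{-\mu\tau/2}.$$
Since $\Delta v=Pv+D_tv$, interior elliptic regularity bounds $[\Delta,\chi]v$ by $C\tau$ in $H^{-1}(\mathbb R;L^2)$. This commutator is supported where $\phi\le-c_0$. Hence $\|Q_\tau[\Delta,\chi]v\|\le C\tau e^{-c_0\tau}$.

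Lemma 2.2, applied to $\chi v$, now yields
$$\|Q_\tau\chi v\|\le C\tau^{-1/2}\|Q_\tau\chi v\|+Ce^{-c_0\tau}.$$
Let $V'$ be a neighborhood of $x_0$ on which $\chi=1$ and $\phi>-c_0/2$. For large $\tau$ we obtain
$$\big\|e^{-\mu|D_t|^{1/2}}v\big\|_{L^2(\mathbb R\times V')}\le Ce^{-c_0\tau/2}.$$
The function $\psi(t)=e^{-(t-t_0)^2}$ satisfies $e^{\mu|D_t|^{1/2}}\psi\in L^2(\mathbb R)$. Thus $\int\psi v\,dt=O(e^{-c_0\tau/2})$ in $L^2(V')$.

On the other hand, $(M\tau/\pi)^{1/2}\int\psi v\,dt\to z(t_0)$ in $L^2$ as $\tau\to\infty$. So $z(t_0)=0$ in $V'$. As $V'$ does not depend on $t_0$, we get $x_0\in\mathcal O$, a contradiction. ∎

## 3. Gevrey regularity of complete trajectories

This section is deterministic.

### 3.1. Toolbox for the nonlinear flow

Put $\mathcal N(u)=f(|u|^2)u$ and $p=2m+1$. Let $F(s)=c_1s+\int_0^sf$, with $c_1$ so large that $F(s)$ and $sF'(s)$ are comparable to $s+s^{m+1}$ for $s\ge0$. With $\varrho=|u|^2$, define
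$$\mathcal E(u)=\frac12\int|\nabla u|^2+F(\varrho),$$
$$G(u,\eta)=\gamma\int\big(F(\varrho)-\varrho F'(\varrho)\big)+\operatorname{Im}\int\big(F'(\varrho)\eta-\Delta\eta\big)\bar u.$$
The following proposition is proved in Appendix A.

**Proposition 3.1** (A priori bounds). *There is $\alpha>0$ with the following property. Let $\mathcal K\subset E$ be bounded. For $u_0\in\mathcal H$ and any force with blocks in $\mathcal K$, equation (1.1) has a unique solution in $C([0,\infty);\mathcal H)\cap L^p_{\rm loc}([0,\infty);C^\alpha)$. It satisfies*
$$\frac d{dt}\mathcal E(u)+2\gamma\mathcal E(u)=G(u,\eta).\tag{3.1}$$
*There is $r_0$, and for each $r$ there are $C_r,T_r$, all independent of the choice of blocks, such that $\|u_0\|_{\mathcal H}\le r$ implies*
$$\|u(t)\|_{\mathcal H}+\|u\|_{L^p(t,t+1;C^\alpha)}\le C_r\quad(t\ge0),\qquad\|u(t)\|_{\mathcal H}\le r_0\quad(t\ge T_r).$$

We consider linear operators of the form
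$$Lw=Pw+i\gamma w-qw-\tilde q\bar w,\qquad q\text{ real},\quad q,\tilde q\in L^1(0,1;C(\mathcal M)).\tag{3.2}$$
By Duhamel's formula, the equation $Lw=h\in L^1L^2$ is well posed in $C([0,1];L^2)$, forward and backward in time.

The difference of two solutions of (1.1) satisfies $L_{u,u'}(u'-u)=\eta'-\eta$, where $L_{u,u'}$ has the form (3.2). Its coefficients $q$ and $\tilde q$ are the averages of $f(|v|^2)+|v|^2f'(|v|^2)$ and of $v^2f'(|v|^2)$ over the segment $v\in[u,u']$. We write $L_u=L_{u,u}$. We shall use the interpolation inequality
$$\|w\|_{L^pL^\infty}\le C\|w\|_{L^\infty L^2}^{\vartheta}\|w\|_{L^pC^\alpha}^{1-\vartheta},\tag{3.3}$$
valid on unit time intervals for some $\vartheta\in(0,1)$.

For $\eta\in E$, let $S(u_0,\eta)=u(1)$. Define real-linear operators $J=J(u_0,\eta)$ and $D=D(u_0,\eta)$ by
$$w(1)=Jw(0)+Dh\qquad\text{whenever }L_uw=h.$$

**Lemma 3.2.** *Equip bounded subsets of $\mathcal H\times E$ with the distance $d=\|u_0'-u_0\|+\|\eta'-\eta\|_{L^2L^2}$. On such sets, $S$ is Lipschitz with values in $L^2$. The operators $J:L^2\to L^2$ and $D:L^1L^2\to L^2$ depend continuously on $(u_0,\eta)$ in norm, and*
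$$\|S(u_0',\eta')-S(u_0,\eta)-J(u_0'-u_0)-D(\eta'-\eta)\|\le Cd^{1+\vartheta}.$$

*Proof.* The coefficients are polynomials of degree $2m<p$ in the solutions and their conjugates, so they are bounded in $L^1L^\infty$. Gronwall's lemma gives $\|u'-u\|_{L^\infty L^2}\le Cd$. By (3.3), the coefficients of $L_{u,u'}$ and $L_{u'}$ then differ from those of $L_u$ by $O(d^\vartheta)$ in $L^1L^\infty$. A second use of Gronwall's lemma proves the remaining claims. ∎

### 3.2. The linearized operator at high frequency

**Lemma 3.3.** *Let $(q,\tilde q)$ in (3.2) range over a relatively compact subset $\mathcal C$ of $L^1(0,1;C(\mathcal M))^2$. There is $C$ such that $Lw=h$ implies*
$$\|w(1)\|\le e^{-\gamma/2}\|w(0)\|+C\|w\|_{L^\infty H^{-2}}+C\|h\|_{L^1L^2}.\tag{3.4}$$

*Proof.* Set $W=\|w(0)\|+\|h\|_{L^1L^2}$. Then $\|w\|_{L^\infty L^2}\le CW$, and $\partial_tw=-i\Lambda w+g$ with $\|g\|_{L^1L^2}\le CW$. Since $q$ is real,
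$$e^{2\gamma}\|w(1)\|^2-\|w(0)\|^2=2\operatorname{Im}\int_0^1\!\!\int e^{2\gamma t}\big(\tilde q\,\bar w^2+h\bar w\big).\tag{3.5}$$

Let $\beta\in C^\infty([0,1]\times\mathcal M)$. Multiplication by $\beta$ preserves $H^2=D(\Lambda)$. Hence the bilinear form $\mathsf B_\beta(w_1,w_2)=\int\beta w_1\Lambda^{-1}w_2$ is bounded on $H^{-2}\times L^2$ and on $L^2\times H^{-2}$. We may therefore differentiate:
$$\frac d{dt}\mathsf B_\beta(w,w)=-2i\int\beta w^2-i\int w\,[\Lambda,\beta]\Lambda^{-1}w+\mathsf B_{\partial_t\beta}(w,w)+\mathsf B_\beta(g,w)+\mathsf B_\beta(w,g).$$
The commutator $[\Lambda,\beta]$ has order one. Integrating in time, we find
$$\Big|\int_0^1\!\!\int\beta w^2\Big|\le C_\beta W\|w\|_{L^\infty H^{-1}}\le C_\beta W^{3/2}\|w\|_{L^\infty H^{-2}}^{1/2}.$$

Given $\varepsilon>0$, finitely many such $\beta$ approximate all the functions $e^{2\gamma t}\overline{\tilde q}$ within $\varepsilon$ in $L^1L^\infty$. The right-hand side of (3.5) is thus at most
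$$C\varepsilon W^2+C_\varepsilon\big(\|w\|_{L^\infty H^{-2}}^2+\|h\|_{L^1L^2}^2\big).$$
Choosing $\varepsilon$ small gives (3.4). ∎

Suppose now that $Lw=h$ on $\mathbb R$, that $w\in L^\infty(\mathbb R;L^2)$, and that all integer translates of the coefficients belong to $\mathcal C$. Apply (3.4) on each $[n,n+1]$ and take the supremum over $n$. This gives
$$\|w\|_{L^\infty(\mathbb R;L^2)}\le C\|w\|_{L^\infty(\mathbb R;H^{-2})}+C\sup_n\|h\|_{L^1(n,n+1;L^2)}.\tag{3.6}$$

### 3.3. From the high frequency estimate to Gevrey regularity

**Proposition 3.4.** *Let $u$ solve the equation in (1.1) on all of $\mathbb R$, with $\sup_{n\in\mathbb Z}\|u(n)\|_{\mathcal H}\le r$ and with blocks in a bounded set $\mathcal K\subset E$. Then $\sup_t\|u(t)\|_{H^2}\le C(r,\mathcal K)$. If moreover $\eta\in\mathcal G^2(\mathbb R;H^2)$, then $u\in\mathcal G^2(\mathbb R;H^2)$.*

*Proof.* Write $\delta_su=(u(\cdot+s)-u)/s$ for $0<s\le1$. Unless stated otherwise, time norms are taken over $\mathbb R$.

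*Step 1: the first derivative.* Consider the restrictions of all such trajectories to unit intervals, translated to $[0,1]$. They are bounded in $L^\infty H^1$, in $W^{1,\infty}H^{-1}$ and in $L^pC^\alpha$. By Ascoli's theorem and (3.3), they are relatively compact in $L^p(0,1;C(\mathcal M))$. So (3.6) holds uniformly for $L_u$ and for $L_{u,u(\cdot+s)}$.

Apply it to $w=\delta_su$ and $h=\delta_s\eta$. The right-hand side is bounded independently of $s$. Hence $\partial_tu$ is bounded in $L^\infty L^2$. By Sobolev embedding, $\mathcal N(u)$ is bounded there too. The equation then bounds $u$ in $L^\infty H^2$, and hence in $L^\infty L^\infty$.

*Step 2: higher derivatives.* Assume now that $\eta$ is Gevrey, and write $u_k=\partial_t^ku$. Suppose, for some $k\ge1$, that $u_k\in L^\infty L^2$ and that all lower derivatives belong to $L^\infty H^2$. Then $L_uu_k=\partial_t^k\eta+\mathcal R_k$, where
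$$\mathcal R_k=\sum_{n=2}^{2m+1}\frac1{n!}\sum_{\substack{k_1+\dots+k_n=k\\k_i\ge1}}\frac{k!}{k_1!\cdots k_n!}\,\mathcal N^{(n)}(u)[u_{k_1},\dots,u_{k_n}].\tag{3.7}$$
In particular, $\delta_su_k$ is bounded in $L^\infty H^{-2}$ uniformly in $s$.

Put $y=\|\delta_su_k\|_{L^\infty L^2}$, which is finite for each $s$. The equation for $\partial_t^{k-1}u$ bounds $\delta_s\partial_t^{k-1}u$ by $C(1+y)$ in $L^\infty H^2$. The same function is bounded by $C$ in $L^\infty L^2$. As $H^{7/4}\subset L^\infty$, interpolation gives
$$\|\delta_s\partial_t^ju\|_{L^\infty L^\infty}\le C(1+y)^{7/8},\qquad j<k.$$

Apart from $\delta_s\partial_t^k\eta$, each term of $L_u\delta_su_k$ contains one of these difference quotients, at most one translate of $u_k$, and bounded factors. So (3.6) gives $y\le C(1+y)^{7/8}$, uniformly in $s$. Therefore $u_{k+1}\in L^\infty L^2$, and the equation gives $u_k\in L^\infty H^2$. By induction this holds for all $k$.

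*Step 3: growth of the derivatives.* For $k\ge1$, set
$$Z_k=\|\partial_t^ku\|_{L^\infty L^2}+\|\partial_t^{k-1}u\|_{L^\infty H^2},\qquad h_k=\|\partial_t^k\eta+\mathcal R_k\|_{L^\infty L^2}.$$
For $k\ge2$, the equation for $u_{k-1}$ gives
$$\|u_k\|_{L^\infty H^{-2}}\le C(Z_{k-1}+h_{k-1}),\qquad\|u_{k-1}\|_{L^\infty H^2}\le C\big(\|u_k\|_{L^\infty L^2}+Z_{k-1}+h_{k-1}\big).$$
Together with (3.6), this yields
$$Z_k\le C(Z_{k-1}+h_{k-1}+h_k),\tag{3.8}$$
with $C$ independent of $k$.

Let $C_*=1+\max_{j\le2m+2}Z_j$. We claim that, for $A$ large enough,
$$Z_j\le C_*A^{\max(j-2,0)}j!^2\qquad\text{for all }j\ge1.\tag{3.9}$$
This is clear for $j\le2m+2$. Let $k\ge2m+3$, assume (3.9) for $j<k$, and take $l\in\{k-1,k\}$.

In a term of $\mathcal R_l$, order the indices so that $k_1$ is the largest. Then $2\le k_1<k$, and $k_i+1<k$ for $i\ge2$. We estimate $u_{k_1}$ in $L^2$ by $Z_{k_1}$, and every other $u_{k_i}$ in $L^\infty$ by $CZ_{k_i+1}$. The resulting power of $A$ is $l-2-(n-1)\le l-3$. Moreover,
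$$\frac{l!}{k_1!\cdots k_n!}\ge\prod_{i\ge2}\binom{2k_i}{k_i}\ge\prod_{i\ge2}2^{k_i}.$$
The term is therefore at most $CA^{l-3}l!^2\prod_{i\ge2}2^{-k_i}(k_i+1)^2$.

Summing over the indices, we get $\|\mathcal R_l\|_{L^\infty L^2}\le CA^{l-3}l!^2$. The same bound holds for $\partial_t^l\eta$ once $A$ exceeds its Gevrey constant $R$. Now (3.8) gives $Z_k\le CA^{k-3}k!^2$, with $C$ independent of $k$ and $A$. Taking $A\ge C$ closes the induction, and (3.9) proves the proposition. ∎

## 4. The mixing theorems

### 4.1. Stabilization near the attracting set

Fix $B,R$. For $0\le\delta\le1$, set
$$\mathcal K_\delta=\{\eta\in E:\|\eta\|_R\le B\}+\{\eta\in E:\|\eta\|_E\le\delta\}.$$
These sets are bounded in $E$ and compact in $L^2L^2$. Unless stated otherwise, all topologies below are those of $L^2$.

Let $r_0$ be given by Proposition 3.1 for $\mathcal K_1$. Let $\mathcal B$ be the closure of the set of all values $u(n)$, $n\ge0$, with $\|u_0\|_{\mathcal H}\le r_0$ and blocks in $\mathcal K_1$. It is bounded in $\mathcal H$ and compact in $L^2$, and $S(\mathcal B\times\mathcal K_1)\subset\mathcal B$. Define
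$$X^0_\delta=\mathcal B,\qquad X^{n+1}_\delta=S(X^n_\delta\times\mathcal K_\delta),\qquad\mathcal A=\bigcap_{n\ge1}X^n_{1/n}.$$
The compact sets $X^n_\delta$ decrease with $n$ and increase with $\delta$.

By compactness, every point of $\mathcal A$ has a preimage under $S$ in $\mathcal A\times\mathcal K_0$. So the solution associated with any $(u_0,\eta)\in\mathcal A\times\mathcal K_0$ extends to a bounded solution on $\mathbb R$ with blocks in $\mathcal K_0$. By Proposition 3.4, the coefficients of $L_u$ belong to $\mathcal G^2(\mathbb R;L^\infty)$.

**Lemma 4.1.** *For $(u_0,\eta)\in\mathcal A\times\mathcal K_0$, the real span of the vectors $De_j$ is dense in $L^2$.*

*Proof.* Every continuous real-linear functional on $L^2$ has the form $w\mapsto\operatorname{Im}\int w\bar z_1$. Suppose that one of them vanishes on all $De_j$. With $q,\tilde q$ the coefficients of $L_u$, solve
$$Pz=(q+i\gamma)z+\tilde q\bar z,\qquad z(1)=z_1.$$
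If $L_uw=h$, then $\frac d{dt}\operatorname{Im}\int w\bar z=-\operatorname{Re}\int h\bar z$. Hence $\operatorname{Re}\iint e_j\bar z=0$ for all $j$, and (N2) gives $z=0$ in $I\times\omega$. By Proposition 2.1, $z=0$ in $I\times\mathcal M$. Uniqueness for the Cauchy problem gives $z_1=0$. ∎

For $\xi\in\mathbb R^N$, write $D_N\xi=\sum_{j\le N}\xi_jDe_j$.

**Proposition 4.2** (Stabilization). *There are $N$, $\delta>0$ and a set $X=X^{n}_\delta$, together with a bounded Lipschitz map $\Theta:L^2\times L^2L^2\to\mathcal L(L^2,\mathbb R^N)$, such that*
$$\|J+D_N\Theta\|_{L^2\to L^2}\le e^{-\gamma/4}\qquad\text{on }X\times\mathcal K_\delta.\tag{4.1}$$

*Proof.* Fix a point of $\mathcal A\times\mathcal K_0$, and let $\Pi_\lambda=\mathbf 1_{\Lambda\le\lambda^2}$. Suppose that $L_uw_n=0$ and $w_n(0)\rightharpoonup0$. Then $w_n(t)\rightharpoonup0$ for each $t$. By compact embedding and equicontinuity, $w_n\to0$ in $C([0,1];H^{-2})$. Lemma 3.3 therefore shows that
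$$\limsup_{\lambda\to\infty}\|J(1-\Pi_\lambda)\|\le e^{-\gamma/2}.$$

The operator $J\Pi_\lambda$ has finite rank. By Lemma 4.1, it can be approximated in norm by operators $-D_N\Theta_0$ with $\Theta_0\in\mathcal L(L^2,\mathbb R^N)$. We thus find $N$ and $\Theta_0$ with $\|J+D_N\Theta_0\|<e^{-\gamma/4}$. By Lemma 3.2, this inequality persists on the intersection of $\mathcal B\times\mathcal K_1$ with an open ball around the chosen point.

Cover $\mathcal A\times\mathcal K_0$ by finitely many such balls $U_i$, with operators $\Theta_i$ and a common $N$. The compact sets $X^n_{1/n}\times\mathcal K_{1/n}$ decrease to $\mathcal A\times\mathcal K_0$, so one of them lies in $\bigcup U_i$. For this $n$, put $\delta=1/n$ and $X=X^n_\delta$.

Finally, choose Lipschitz functions $0\le\chi_i\le1$, supported in $U_i$, with sum $1$ on $X\times\mathcal K_\delta$. By convexity of the norm, $\Theta=\sum\chi_i\Theta_i$ satisfies (4.1). ∎

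These are the $N$ and $\delta$ of Theorem 1.2. Under (1.2), all blocks belong to $\mathcal K_\delta$ almost surely. The set $X$ is invariant, and every solution enters it by a time that depends only on a bound for $\|u_0\|_{\mathcal H}$. Every stationary measure on $\mathcal H$ is therefore carried by $X$. By the Markov property, it suffices to prove (1.3) uniformly for $u_0\in X$.

### 4.2. Using the stabilization: mixing in the $L^2$ norm

We use the transformation of measures from [Shi15] and a truncated distance as in [HM08]. For a bounded sequence $\xi$, write $\eta(\xi)=\sum b_j\xi_je_j$. The Markov operator is
$$\mathfrak P\varphi(u)=\mathbb E\,\varphi\big(S(u,\eta(\xi))\big),$$
where $\xi$ has the product law given by (N1). This operator is Feller on the compact set $X$, so a stationary measure $\nu$ exists.

Let $u,u'\in X$ and $d=\|u'-u\|$. Define $T\xi$ by
$$(T\xi)_j=\xi_j+b_j^{-1}\big[\Theta(u,\eta(\xi))(u'-u)\big]_j\quad(j\le N),\qquad(T\xi)_j=\xi_j\quad(j>N).$$
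For small $d$, Lemma 3.2 and (4.1) give
$$\|S(u',\eta(T\xi))-S(u,\eta(\xi))\|\le e^{-\gamma/4}d+Cd^{1+\vartheta}\le e^{-\gamma/8}d.\tag{4.2}$$

Freeze the coordinates $j>N$. Then $T-\mathrm{Id}$ is a map of $\mathbb R^N$ whose supremum norm and Lipschitz constant are $O(d)$. Hence $T$ is bi-Lipschitz for small $d$. The density $\rho=\rho_1\otimes\dots\otimes\rho_N$ is Lipschitz and compactly supported, so
$$\int_{\mathbb R^N}\big|\rho-(\rho\circ T)\det T'\big|\le Cd.$$
This bound is uniform in the frozen coordinates. The laws of $\xi$ and $T\xi$ are therefore within $Cd$ in total variation.

Put $\mathsf d(u,u')=\min(1,\|u-u'\|/\varepsilon)$, and let $\varphi$ be $1$-Lipschitz on $X$ for $\mathsf d$. Extend it to $L^2$ with the same constant. Its oscillation is at most $1$. If $d<\varepsilon$, then (4.2) and the total variation bound give
$$|\mathfrak P\varphi(u')-\mathfrak P\varphi(u)|\le(e^{-\gamma/8}+C\varepsilon)\,\mathsf d(u,u').\tag{4.3}$$
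Fix $\varepsilon$ so small that the preceding estimates hold and $\kappa=e^{-\gamma/8}+C\varepsilon<1$. If $d\ge\varepsilon$, the left-hand side of (4.3) is at most $1=\mathsf d(u,u')$. So $\mathfrak P$ does not increase Lipschitz constants.

To treat distant points, we use the mass estimate
$$\|u(n)\|\le e^{-\gamma n}\|u_0\|+\gamma^{-1}\sup_{0\le t\le n}\|\eta(t)\|.$$
By (N1) and the convergence of $\sum|b_j|\|e_j\|_E$, a block is arbitrarily small with positive probability. Hence there are $n_0$ and an event of probability $p_0>0$ on which $\|u(n_0)\|\le\varepsilon/4$ for every $u_0\in X$. It follows that
$$|\mathfrak P^{n_0}\varphi(u')-\mathfrak P^{n_0}\varphi(u)|\le1-p_0/2,\qquad u,u'\in X.$$

Combine this with (4.3), applied to $\mathfrak P^{n_0-1}\varphi$. We see that $\mathfrak P^{n_0}$ multiplies Lipschitz constants by at most $\max(\kappa,1-p_0/2)<1$. Therefore
$$\sup_X\Big|\mathfrak P^n\varphi-\int\varphi\,d\nu\Big|\le Ce^{-cn},$$
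and $\nu$ is unique. On $X$, the distance $\mathsf d$ is equivalent to the $L^2$ distance. By Kantorovich–Rubinstein duality, for $u_0\in X$ we can couple $u(n)$ with a random variable $v_n$ of law $\nu$ so that
$$\mathbb E\|u(n)-v_n\|\le Ce^{-cn}.\tag{4.4}$$

### 4.3. Improving the norm: end of the proof of Theorem 1.2

By stationarity, $\nu$ is carried by $\bigcap_nX^n_\delta$. As for $\mathcal A$, each point of this set lies on a bounded solution defined on $\mathbb R$. The first part of Proposition 3.4 shows that the set is bounded in $H^2$.

By (3.1), we have $\mathfrak P\mathcal E=e^{-2\gamma}\mathcal E+\Gamma$, where
$$\Gamma(u_0)=\mathbb E\int_0^1e^{2\gamma(t-1)}G(u(t),\eta(t))\,dt.$$
The force is bounded in $L^\infty H^2$, and $H^s\subset L^{2m+2}$ for some $s<1$. By interpolation, $\Gamma$ and $2\mathcal E-\|\cdot\|_{H^1}^2$ are Hölder continuous on $X$ for the $L^2$ distance. By (4.4) and Jensen's inequality, their expectations converge exponentially fast. From here on, $c>0$ may decrease from line to line.

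The numbers $x_n=\mathbb E\,\mathcal E(u(n))-\int\mathcal E\,d\nu$ thus satisfy $x_{n+1}=e^{-2\gamma}x_n+O(e^{-cn})$. Consequently
$$\mathbb E\|u(n)\|_{H^1}^2-\mathbb E\|v_n\|_{H^1}^2=O(e^{-cn}).$$
Now use the identity
$$\|u(n)-v_n\|_{H^1}^2=\|u(n)\|_{H^1}^2-\|v_n\|_{H^1}^2-2\operatorname{Re}\big(u(n)-v_n,\Lambda v_n\big).$$
Since $\Lambda v_n$ is bounded in $L^2$, (4.4) gives $\mathbb E\|u(n)-v_n\|_{H^1}^2\le Ce^{-cn}$. This proves (1.3). ∎

### 4.4. Proof of Theorem 1.4

The blocks now belong to $\mathcal K_0$, so $\nu$ is carried by $\bigcap_nX^n_0\subset\mathcal A$. Fix $u\in\mathcal A$ and a Borel null set $Z\subset\mathbb R^l$.

By Lemma 3.2, the map $\xi\mapsto\pi S(u,\eta(\xi))$ is $C^1$ in any finite set of coordinates. Its partial derivatives are $b_j\pi De_j$. Let $O_n$ be the set of $\xi\in[-1,1]^{\mathbb N}$ at which the first $n$ of these vectors span $\mathbb R^l$. By Lemma 4.1, the sets $O_n$ cover $[-1,1]^{\mathbb N}$.

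The preimage of a null set under a $C^1$ submersion is null. By Fubini's theorem, the event $\{\xi\in O_n,\ \pi S(u,\eta(\xi))\in Z\}$ has probability zero. Sum over $n$ and integrate in $u$ against $\nu$. Stationarity gives $\nu(\pi^{-1}Z)=0$. ∎

## Appendix A. Tools: proof of Proposition 3.1

Identity (3.1) can be rewritten as
$$\frac d{dt}\mathcal E(u)=-\gamma\int\big(|\nabla u|^2+\varrho F'(\varrho)\big)+\operatorname{Im}\int\big(\nabla\eta\cdot\nabla\bar u+F'(\varrho)\eta\bar u\big).$$
By Young's inequality, the right-hand side is at most $-c\mathcal E(u)+C$. Any solution satisfying (3.1) therefore stays bounded in $H^1$ and enters a fixed ball of $H^1$.

### A.1. Surfaces

Let $1/p+1/\ell=1/2$. We use the Strichartz estimate
$$\|e^{it\Delta}v\|_{L^p(0,1;L^\ell)}\le C\|v\|_{H^{4/(3p)}}.$$
It is proved in [BSS08] for manifolds with boundary, and in [BGT04], with a smaller loss, for closed manifolds.

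Suppose that $v$ is spectrally localized at $\Lambda^{1/2}\sim\lambda$. Write $v=e^{\Delta/\lambda^2}\tilde v$. The operator $e^{\Delta/\lambda^2}$ maps $L^\ell$ to $L^\infty$ with norm $O(\lambda^{2/\ell})$. Using also $H^3\subset C^1$, we find
$$\|e^{it\Delta}v\|_{L^pL^\infty}\le C\lambda^{-2/(3p)}\|v\|_{H^1},\qquad\|e^{it\Delta}v\|_{L^\infty C^1}\le C\lambda^2\|v\|_{H^1}.$$
Interpolation and dyadic summation give $\|e^{it\Delta}v\|_{L^pC^\alpha}\le C\|v\|_{H^1}$ for all $v\in H^1$ and some $\alpha>0$.

On an interval of length $T\le1$,
$$\|\mathcal N(u)\|_{L^1H^1}\le CT^{1/p}\big(1+\|u\|_{L^pL^\infty}^{2m}\big)\|u\|_{L^\infty H^1},$$
and there is a corresponding bound for differences. The contraction principle gives a local solution in $CH^1\cap L^pC^\alpha$. Its lifespan and norm are controlled by $\|u_0\|_{H^1}$ and $\mathcal K$.

Since $\mathcal N(u)\in L^1H^1$ and $\partial_tu\in L^\infty H^{-1}$, both terms of $\mathcal E(u)$ can be differentiated, which gives (3.1). The $H^1$ bound then proves the proposition in case (A).

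### A.2. Three-dimensional manifolds

As $H^2$ is an algebra embedded in $C^{1/2}$, local well-posedness and (3.1) are immediate. It remains to bound the $H^2$ norm. We combine estimates from [BGT04, PTV17], which allow exponential growth, with Ball's energy method [Bal04], which removes it.

*Step 1: Strichartz bounds.* Let $u=\sum u_\lambda$ be a smooth dyadic spectral decomposition. At frequency $\lambda$, the $L^1\to L^\infty$ norm of $e^{it\Delta}$ is $O(|t|^{-3/2})$ for $|t|\le c/\lambda$ [BGT04]. Apply the endpoint estimates of [KT98] on intervals of this length and sum. On any interval $[t_0,t_1]$ of length at most one, we get
$$\|u_\lambda\|_{L^2L^6}\le C\big(\|u_\lambda(t_0)\|+\lambda^{1/2}\|u_\lambda\|_{L^2L^2}+\|(Pu)_\lambda\|_{L^2L^{6/5}}\big).\tag{A.1}$$
For a solution bounded in $H^1$, the function $Pu$ is bounded in $W^{1,6/5}$. The Littlewood–Paley inequalities in $L^6$ and $L^{6/5}$ therefore give
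$$\int_{t_0}^{t_1}\|\nabla u\|_{L^6}^2\,dt\le C+C\int_{t_0}^{t_1}\|u\|_{H^{3/2}}^2\,dt.\tag{A.2}$$
Here and in Step 2, constants depend only on $\mathcal K$ and the $H^1$ bound.

*Step 2: a modified energy.* Let $w=\partial_tu$. The equation gives
$$\operatorname{Im}(u^2\bar w^2)=\partial_t\varrho\,\operatorname{Im}(u\bar w)=\partial_t\varrho\,\Big(-\tfrac12\Delta\varrho+|\nabla u|^2+\varrho^2+\operatorname{Re}(\bar u\eta)\Big).$$
Set $Y=\|w\|^2-\frac12\|\nabla\varrho\|^2-\frac23\int\varrho^3$. Since $L_uw=\partial_t\eta$, we obtain
$$Y'+2\gamma\|w\|^2=2\int\partial_t\varrho\,\big(|\nabla u|^2+\operatorname{Re}(\bar u\eta)\big)+2\operatorname{Im}\int\partial_t\eta\,\bar w.$$
We have $\|w\|=\|\Delta u\|+O(1)$ and $\|\nabla\varrho\|^2\le C\|u\|_{H^2}$. For large $C_1$, the quantity $y=(Y+C_1)^{1/2}$ is thus comparable to $1+\|u\|_{H^2}$. Hölder's inequality gives
$$y'+\gamma y\le C\big(1+\|\partial_t\eta\|+\|\nabla u\|_{L^6}^2\big).\tag{A.3}$$
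As $\|u\|_{H^{3/2}}^2\le Cy$, estimates (A.2) and (A.3) give global existence, with at most exponential growth in $H^2$.

*Step 3: the energy identity for weak solutions.* Let $u\in L^\infty H^1$ be any weak solution. On a unit interval, (A.1) and Bernstein's inequality give $\|u_\lambda\|_{L^2L^\ell}\le\lambda^{-3/\ell}c_\lambda$ for $\ell\ge6$. The sequence $(c_\lambda)$ is square summable and independent of $\ell$. Hence $\|u\|_{L^2L^\ell}=o(\ell^{1/2})$ as $\ell\to\infty$.

The difference $v$ of two such solutions satisfies
$$\Big|\frac d{dt}\|v\|^2\Big|\le C\big(1+\|u\|_{L^{2\ell}}^2+\|u'\|_{L^{2\ell}}^2\big)\|v\|^{2-3/\ell}.$$
If $v$ vanishes at one time, then $\|v(t)\|^{3/\ell}=o(1)$ as $\ell\to\infty$. So $v=0$. This is the uniqueness argument of [BGT04].

Galerkin approximations started from $u(t_0)$ therefore converge weakly to $u$, in both time directions. Lower semicontinuity gives
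$$e^{2\gamma t}\mathcal E(u(t))\le e^{2\gamma t_0}\mathcal E(u(t_0))+\int_{t_0}^te^{2\gamma s}G(u,\eta)\,ds$$
for all $t,t_0$. Exchanging $t$ and $t_0$ shows that equality holds.

*Step 4: asymptotic compactness in $H^1$.* Take solutions $u^n$ starting in the absorbing ball of $H^1$, with blocks in $\mathcal K$, and times $t_n\to\infty$. Along a subsequence, $u^n(t_n+\cdot)$ converges locally uniformly in $H^s$, for all $s<1$. The translated forces converge locally uniformly in $H^1$ and stay bounded in $H^2$. The limit is a weak solution $u\in L^\infty(\mathbb R;H^1)$, and $G$ passes to the limit. By (3.1) and Step 3,
$$\lim_n\mathcal E(u^n(t_n))=\int_{-\infty}^0e^{2\gamma s}G(u,\eta)\,ds=\mathcal E(u(0)).$$
So $u^n(t_n)$ converges strongly in $H^1$.

It follows that for each $\varepsilon>0$ there are $\lambda,T$ such that all these solutions satisfy $\|(1-\Pi_\lambda)u(t)\|_{H^1}\le\varepsilon$ for $t\ge T$.

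*Step 5: conclusion.* At such times, $\|u\|_{H^{3/2}}^2\le C\varepsilon y+C_\varepsilon$. Insert this in (A.2) and (A.3). For small $\varepsilon$ we get first $\sup_{[n,n+1]}y\le2y(n)+C_\varepsilon$, and then
$$y(n+1)\le(e^{-\gamma}+C\varepsilon)\,y(n)+C_\varepsilon.$$
The constants no longer depend on the initial datum. Fixing $\varepsilon$ with $e^{-\gamma}+C\varepsilon<1$ gives an absorbing ball in $H^2$. Step 2 bounds the solution at earlier times. ∎
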